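\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\E{{\sf E}}
\def\TT{\mathcal{T}}\def\BB{\mathcal{B}}\def\ZZ{\mathcal{Z}}
\def\OO{\mathcal{O}}\def\NN{\mathcal{N}}
\def\ph{\varphi}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{}

\title{\bf Exchangeable random measures in every dimension,\\
and limits of sparse hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all jointly exchangeable random measures on $\R_+^d$, for
every $d$. The case $d=2$ is Kallenberg's theorem of 1990, on which the
theory of graphexes rests. In general, such a measure is a local function
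of one universal hierarchy of Poisson processes. The proof decorates finite
sets of points by measures and describes these decorations by measure
valued kernels. We also obtain a criterion for local finiteness, a
uniqueness theorem, and the limit objects of sampling convergent sequences
of sparse hypergraphs with unbounded edge multiplicities.
\end{abstract}

\tableofcontents

\section{Introduction}

The aim of this paper is to prove the representation theorem needed for a
sampling limit theory of sparse hypergraphs. For dense objects, such a
theorem is available in every dimension. It is the description of
exchangeable arrays by Aldous \cite{Ald81} and Hoover \cite{Hoo}, which
corresponds to the hypergraph limits of Elek and Szegedy \cite{ES}; see
\cite{Aus}.

In the sparse theory, nodes are labelled by real numbers and the array is
replaced by a random measure on $\R_+^d$. This measure is \emph{jointly
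exchangeable} if its law does not change when the same measure preserving
rearrangement of $\R_+$ is applied in all coordinates. The classification
problem goes back to Aldous \cite[Section 15]{Ald85}, and Kallenberg
\cite{Kal90} solved it for $d=2$. His theorem underlies the random graph
models of Caron and Fox \cite{CF}, Veitch and Roy \cite{VR}, and Borgs,
Chayes, Cohn and Holden \cite{BCCH}. It also provides the limit objects,
called graphexes, for sampling convergence of graphs \cite{BCCV} and of
multigraphs \cite{BCDS}.

Exchangeable arrays and continuous exchangeable sheets have been classified
in all dimensions \cite[Chapters 7 and 8]{Kal05}, but the theory of
exchangeable measures \cite[Chapter 9]{Kal05} stops at the plane. To our
knowledge the problem has remained open for every $d\ge3$, even for simple
point processes. Theorem \ref{THM:MAIN} solves it for all $d$, without
moment assumptions.

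The answer can be described as follows. In the plane there are three kinds
of edges: edges between two nodes of a basic Poisson process, edges from
such a node to a private leaf, and isolated edges. In higher dimension a
\emph{set} of nodes can have private nodes. These may come in inseparable
groups, may form edges with unrelated nodes, and may have private nodes of
their own. The dependences inside an edge form a preorder, and every
preorder occurs, so the three kinds of edges become $9$ for $d=3$ and $33$
for $d=4$. We show that, apart from factors of Lebesgue measure, nothing
else can happen.

Our proof has a parallel in the treatment of unbounded edge multiplicities by
Kunszenti-Kov\'acs, Lov\'asz and Szegedy \cite{KLS}. There an edge carries
a measure in place of a number. A weight function puts these measures in
the dual of a separable Banach space, and the limit object is a weak-*
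measurable kernel with values in this dual. We use this device to prove
Lemma \ref{LEM:KERNEL}. Our decorations are attached to sets of
every size. A finite set of positive nodes is decorated by its \emph{link},
a family of counting measures recording how it is attached to the negative
half-line. The links of $k$-sets are then generated from those of smaller
sets by measure valued kernels, whose values may have infinite mass. In
this language one argument handles all kinds of edges. The regularity and
counting lemmas of \cite{KLS} are not needed.

Several other ingredients are classical. Conditioning on an infinite
reserve of indices comes from the proofs of the Aldous--Hoover theorem (see
\cite{Aus}). Randomly permuting short intervals is a standard device in
Kallenberg's work \cite{Kal90,Kal05}. We recognize Poisson processes by
Mecke's equation \cite[Chapter 4]{LP}. Independent variables indexed by the
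down-sets of a fixed partial order appear, for discrete arrays, in the work
of Jung, Lee, Staton and Yang \cite{JLSY}.

After the representation theorem we determine when the representing series
is locally finite (Proposition \ref{PROP:FIN}), and when two
representations give the same law (Theorem \ref{THM:UNIQ}). We then
identify the sampling limits of weighted hypergraphs (Theorem
\ref{THM:LIM}). As a consequence we find all limit laws of polynomials of
bounded degree, with nonnegative coefficients, in sparse Bernoulli
variables. Bhattacharya, Mukherjee and Mukherjee \cite{BMM} treated
quadratic forms with $0$-$1$ coefficients.

\section{Structures and hypergraphexes}

\subsection{Exchangeable measures and structures}

We write $\R_+=[0,\infty)$ and $\R_-=(-\infty,0)$. A \emph{window} is a
bounded interval $[a,b)$ with integers $a<b$. A \emph{shuffle} of $\R_+$ or
$\R$ permutes finitely many dyadic intervals of equal length by
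translations, and fixes all other points. Random measures are assumed to be
finite on bounded sets. A random measure on $\R_+^d$ is \emph{exchangeable}
if its law is invariant under every shuffle, applied in all coordinates at
once. Invariance under all measure preserving bijections will follow.

Fix a sequence of arities $k_1,k_2,\ldots\ge0$. A \emph{structure} on
$D\subseteq\R$ is a sequence $G=(R_1,R_2,\dots)$, where
$R_i\subseteq D^{k_i}$ consists of tuples with distinct entries and has
finitely many elements in each bounded set. The elements of the $R_i$ are
the \emph{edges}, and those with $i\le m$ are the \emph{$m$-edges}. The
entries of edges are the \emph{nodes}. There are countably many nodes, but
they may be dense. We write $G[A]$ for the structure formed by the edges
with all entries in $A$.

Viewing each $R_i$ as a counting measure, we see that the structures on a
Borel set form a standard Borel space, and that nodes and edges can be
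enumerated measurably. A random structure is \emph{exchangeable} if its law
is invariant under shuffles.

\begin{lemma}\label{LEM:RELABEL}
Let $G$ be an exchangeable structure and $W$ a window. Moving the nodes of
$G[W]$ to independent uniform points of $W$ does not change the law of
$G[W]$.
\end{lemma}

\begin{proof}
Let $\ph_n$ permute the dyadic intervals of length $2^{-n}$ in $W$
uniformly at random, independently of $G$. Then $\ph_n(G[W])$ has the law
of $G[W]$. The images of finitely many distinct points under $\ph_n$
converge in law to independent uniform points. Each relation of $G[W]$ is
finite, so $\ph_n(G[W])$ converges in law, as a sequence of finite counting
measures, to the relabelled structure.
\end{proof}

\subsection{The Poisson hierarchy}

We construct a random countable set of nodes in $\R_+$. Each node $v$ gets
a finite \emph{birth set} $b(v)\ni v$ and a \emph{feature} $x_v\in\R_+$. A
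finite set $S$ of nodes is \emph{closed} if $b(v)\subseteq S$ for all
$v\in S$. The empty set is closed.

The construction has levels $k=1,2,\dots$. At level $k$, for every closed
set $P$ of size $j<k$, take a new independent Poisson process with Lebesgue
intensity on
\[
\{t\in\R_+^{k-j}:~t_1<\dots<t_{k-j}\}\times\R_+.
\]
Each point $(t,x)$ of this process gives a \emph{cluster} of nodes
$t_1,\dots,t_{k-j}$. All of them have feature $x$ and birth set
$P\cup\{t_1,\dots,t_{k-j}\}$, and $P$ is their \emph{parent set}. Almost
surely no node is produced twice. Finally, attach independent uniform
variables $u_v\in[0,1]$ to all nodes and $\zeta_S\in[0,1]$ to all closed
sets. We call the result the \emph{Poisson hierarchy} $\Omega$.

A tuple $s=(s_1,\dots,s_k)$ is closed if its entries are distinct and form
a closed set. Its \emph{shape} is the preorder on $[k]$ in which
$i\preceq j$ means $s_i\in b(s_j)$. The equivalence classes of the shape
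correspond to clusters, and its down-sets to closed subsets. The
\emph{type} $\tau(s)$ consists of the shape, the features of the clusters,
the variables $u_{s_i}$, and the variables $\zeta_T$ of the closed subsets,
including $\zeta_\emptyset$. These data are indexed through $[k]$, and
\emph{the type does not contain the positions $s_i$}.

The space $\TT_k$ of types is a finite disjoint union, over all preorders
on $[k]$, of products of half-lines and unit intervals. Let $m_k$ be
Lebesgue measure on it.

For $\tau\in\TT_j$, the \emph{hierarchy $\Omega_\tau$ over $\tau$} is
obtained by the same construction, starting from a tuple $o$ of $j$ extra
nodes outside $\R_+$ whose birth sets and variables are prescribed by
$\tau$. Thus $\Omega$ is the mixture of the $\Omega_\tau$ over
$\tau=\zeta_\emptyset\in\TT_0$. Two properties are immediate from the
construction.
\begin{itemize}
\item The law of $\Omega_\tau$ is invariant under measure preserving
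bijections of $\R_+$.
\item For disjoint sets $A\subseteq\R_+$, the systems of closed sets
contained in $o\cup A$, with their types, are independent.
\end{itemize}

Mecke's equation \cite[Theorem 4.1]{LP} states that a Poisson process $\Pi$
with $\sigma$-finite intensity $\Lambda$ satisfies
$\E\sum_{z\in\Pi}F(z,\Pi-\delta_z)=\int\E F(z,\Pi)\,\Lambda(dz)$ for all
measurable $F\ge0$. Applying it to the clusters of a tuple one at a time,
parents first, we get
\begin{equation}\label{EQ:MECKE}
\E\sum_{\substack{s\in[0,N)^r\\(o,s)\text{ closed}}}
F\bigl(\tau(o,s),\Omega_\tau^s\bigr)
=N^r\int\E F(\sigma,\Omega_\sigma)\,m_r(d\sigma\mid\tau).
\end{equation}
Here $\Omega_\tau^s$ is $\Omega_\tau$ with the entries of $s$ turned into
extra nodes. The measure $m_r(\cdot\mid\tau)$ lives on the types in
$\TT_{j+r}$ whose first $j$ entries form a closed tuple of type $\tau$, and
it is Lebesgue measure in the coordinates not fixed by $\tau$. In
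particular, $m_k(A)$ is the expected number of closed tuples of $\Omega$ in
$[0,1)^k$ with type in $A$.

\subsection{Rules and hypergraphexes}

A \emph{rule} is a sequence of Borel sets $A_i\subseteq\TT_{k_i}$. It
generates the relations
\[
R_i=\{s:~s\text{ is a closed $k_i$-tuple and }\tau(s)\in A_i\}.
\]

For measures we must also allow Lebesgue factors. A \emph{pattern} $\pi$ is
a partition of $[d]$ in which each class is declared \emph{atomic} or
\emph{diffuse}. Let $k(\pi)$ be the number of atomic classes, and order
them by their least elements. For a $k(\pi)$-tuple $s$ of distinct points,
define a measure $\lambda_\pi^s$ on $\R_+^d$ as follows. The coordinates in
the $i$-th atomic class equal $s_i$. The coordinates in each diffuse class
have a common value, and the vector of these values has Lebesgue
distribution. If no class is diffuse, then $\lambda_\pi^s$ is a unit point
mass.

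\begin{definition}
A \emph{hypergraphex} of dimension $d$ is a family $f=(f_\pi)$ of Borel
functions $f_\pi:~\TT_{k(\pi)}\to[0,\infty)$, one for each pattern. It
generates
\begin{equation}\label{EQ:XI}
\xi_f=\sum_\pi\ \sum_{s\text{ closed $k(\pi)$-tuple}}
f_\pi(\tau(s))\,\lambda_\pi^s.
\end{equation}
We call $f$ \emph{admissible} if $\xi_f$ is almost surely finite on bounded
sets, and \emph{unmixed} if it does not depend on $\zeta_\emptyset$.
\end{definition}

Types do not involve positions, so the law of $\xi_f$ is invariant under
all measure preserving bijections of $\R_+$. The same holds for the
relations generated by a rule.

\subsection{Examples}

\begin{example}[The plane]
For $d=2$, the empty set contributes multiples of Lebesgue measure on the
quadrant and on the diagonal. A closed singleton $v$ contributes an atom at
$(v,v)$ and Lebesgue measure on the two axis-parallel lines through this
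point. A closed pair consists of two unrelated nodes, of a parent and a
child, or of one cluster. After redundant variables are merged,
\eqref{EQ:XI} is Kallenberg's formula \cite[Theorem 9.24]{Kal05}.
\end{example}

\begin{example}[Triples]
Up to isomorphism there are nine shapes of closed triples. Five are partial
orders, three have a cluster of size two, and one is a single cluster. In
one of them, each node $a$ of a basic process has its own children $b$, and
the edges are triples $abc$ where $c$ is another basic node. Such a node
$b$ can have infinite degree, although all of its edges contain $a$.
\end{example}

\begin{example}[Every shape is needed]
In a structure generated by a rule, $b(v)$ is almost surely the
intersection of the edges containing $v$, whenever there is such an edge.
Indeed, edges are closed, so each of them contains $b(v)$. Conversely, in
$\Omega_\tau$ either almost surely no edge contains $o$, or for some $N$
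such an edge lies in $o\cup[0,N)$ with positive probability. In the second
case this almost surely happens in two disjoint translates of $[0,N)$, and
the two edges meet exactly in $o$. By \eqref{EQ:MECKE}, this applies to all
closed sets of $\Omega$, in particular to $b(v)$.

So the shape of an edge can be read off from the structure. The rule that
accepts the tuples of one given shape with all features at most $1$ can
therefore not be imitated by other shapes.
\end{example}

\subsection{Measure valued kernels}

We need the disintegration theorem in a form that allows fibres of infinite
mass. We derive it in the manner of \cite[Sections 3.2 and 4.1]{KLS}, using
a weight function and countably many real valued moment functions. For a
kernel $\kappa$ we write $\kappa g(x)=\int g\,d\kappa(x)$.

\begin{lemma}\label{LEM:KERNEL}
Let $q$ and $q'$ be $\sigma$-finite measures on standard Borel spaces $X$
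and $Y$. Let $\psi:~Y\to X$ be Borel, and suppose that $q(A)=0$ implies
$q'(\psi^{-1}A)=0$. Then there are a Borel function $\rho:~Y\to(0,1]$ and a
measurable family of measures $\kappa(x)$, concentrated on $\psi^{-1}(x)$,
such that
\[
\kappa\rho(x)<\infty\quad(x\in X),\qquad q'=\int\kappa(x)\,q(dx).
\]
If $q$ is the image of $q'$, then almost every $\kappa(x)$ is a probability
measure.
\end{lemma}

\begin{proof}
Give $Y$ a compact metric topology with the same Borel sets, and choose
$\rho$ with $\int\rho\,dq'<\infty$. The space $\BB=\{\rho h:~h\in C(Y)\}$,
normed by $\|h\|_\infty$, is separable. The positive elements of its dual
$\ZZ$ are the measures that integrate $\rho$.

For $b\in\BB$, let $w_b$ be the density of the image of $b\,q'$ with
respect to $q$. Let $b$ range over a countable dense rational subspace
containing $\rho$. For almost every $x$, the map $b\mapsto w_b(x)$ is
rational-linear and positive, and so $|w_b(x)|\le w_\rho(x)\|b\|$. It
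therefore extends to a positive element $\kappa(x)\in\ZZ$, and $\kappa$ is
weak-* measurable. We have
$\int_A\kappa b\,dq=\int_{\psi^{-1}A}b\,dq'$ for all $A$ and $b$. Hence
$q\otimes\kappa$ is the image of $q'$ under $y\mapsto(\psi(y),y)$. All
assertions follow, once we put $\kappa(x)=0$ on a null set.
\end{proof}

\section{Representation of exchangeable structures}

An exchangeable structure on $\R_+$ can be carried to $\R$ by a bijection
that translates unit intervals. The result is exchangeable. Its restriction
to $\R_+$ has the original law, since on bounded sets an injection that
translates unit intervals agrees with a shuffle. So in this section $G$ is
an exchangeable structure on $\R$, and we represent $G[\R_+]$.

\subsection{Pinned structures}

A \emph{$k$-pinned structure} $\omega$ is a structure that may also use $k$
symbols $1,\dots,k$, called \emph{pins}, which are regarded as distinct
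from all real numbers. For a $k$-tuple $s$ of distinct reals, $G^s$ is
obtained from $G$ by renaming $s_i$ as pin $i$. Shuffles fix the pins. The
restriction $\omega[A]$ keeps the edges whose real entries lie in $A$.

For a window $W$, let $E(W,m,M)$ be the set of $k$-pinned structures
$\omega$ such that every pin lies in an $m$-edge of $\omega[W]$, and at
most $M$ of the $m$-edges of $\omega[W]$ fail to contain all pins.

\begin{lemma}\label{LEM:PALM}
For each $k\ge0$ there is a measure $Q_k$ on $k$-pinned structures,
invariant under shuffles and under permutations of the pins, such that for
all measurable $F\ge0$,
\begin{equation}\label{EQ:PALM}
\E\sum_sF(s,G^s)=\int_{\R^k}\int F(s,\omega)\,Q_k(d\omega)\,ds.
\end{equation}
The sum is over $k$-tuples of distinct nodes of $G$. Every set $E(W,m,M)$
has finite $Q_k$-measure.
\end{lemma}

\begin{proof}
Let $C(B\times A)$ be the expected number of tuples $s\in B$ of distinct
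nodes with $G^s\in A$, and put $Q_k(A)=C([0,1)^k\times A)$.

Fix $E=E(W,m,M)$ and a window $W'\supseteq W\cup[0,1)$. Let
$B\subseteq(W')^k$, and let $A\subseteq E$ be determined by $\omega[W']$.
The tuples counted by $C(B\times A)$ consist of nodes of $G[W']$. Relabel
this structure as in Lemma \ref{LEM:RELABEL}. The new positions of any $k$
given nodes are uniform, and independent of the structure obtained by
pinning these nodes. Hence
\begin{equation}\label{EQ:PROD}
C(B\times A)=|B|\,Q_k(A).
\end{equation}

Next, choose $M+1$ of the $m$-edges of $G[W]$, or all of them if there are
fewer. If $s\in W^k$ and $G^s\in E$, then every entry of $s$ lies in a
chosen edge. So the number of such $s$ is bounded by a constant, and
\eqref{EQ:PROD} with $B=W^k$ gives $Q_k(E)<\infty$.

Letting $W'$ grow and using the uniqueness theorem for finite measures, we
obtain \eqref{EQ:PROD} for all Borel $A\subseteq E$ and all bounded $B$.
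The countably many sets $E(W,m,M)$ cover all structures $G^s$ that occur,
and \eqref{EQ:PALM} follows. Invariance under a shuffle $\ph$ follows from
\eqref{EQ:PALM} and $(\ph G)^{\ph s}=\ph(G^s)$. Invariance under
permutations of the pins is clear from the definition.
\end{proof}

\subsection{Links}

Write $\omega^-=\omega[\R_-]$. A \emph{$k$-link} is a $k$-pinned structure
on $\R_-$. We decorate every tuple $s$ of distinct points of $\R_+$ by its
link
\[
L(s)=(G^s)^-.
\]
A link is \emph{full} if every pin lies in an edge; in particular all
$0$-links are full. For $k\ge1$, let $\partial\omega$ be obtained from
$\omega$ by deleting the edges that contain all $k$ pins. Let $\omega|_j$
be obtained by deleting the pins $j+1,\dots,k$ and all edges that meet
them.

A pin of a full link $\beta$ is \emph{old} if it lies in an edge of
$\partial\beta$, and \emph{new} otherwise. Let $\OO_k$ be the set of full
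$k$-links all of whose pins are old. For $0\le j<k$, let $\NN_{j,k}$ be the
set of full $k$-links whose old pins are exactly $1,\dots,j$. If
$\beta\in\NN_{j,k}$, then $\beta|_j$ is full. We call a tuple $s$, or its
underlying set, \emph{full} if $L(s)$ is full, and \emph{old} if
$L(s)\in\OO_k$.

Let $q_k$ be the image of $Q_k$ under $\omega\mapsto\omega^-$, restricted
to full links. The sets $E(W,m,M)$ with $W\subseteq\R_-$ cover the full
links, so $q_k$ is $\sigma$-finite.

The next lemma computes the conditional law of a pinned structure, given
its link, by a formula that does not depend on $k$. Call $h$ \emph{local}
if it is a bounded nonnegative Borel function of $\omega[[-N,N)]$ for some
positive integer $N$. For $r\ge1$, let $\ph_r$ interchange $[0,N)$ and
$[-(r+1)N,-rN)$, and put
\[
\bar h(\omega^-)=\limsup_{n\to\infty}\frac1n\sum_{r=1}^nh(\ph_r\omega).
\]
The right side does depend on $\omega^-$ only.

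\begin{lemma}\label{LEM:PREDICT}
If $h$ is local and $g\ge0$ is a Borel function supported on full
$k$-links, then
\[
\int g(\omega^-)h(\omega)\,Q_k(d\omega)=\int g\,\bar h\,dq_k.
\]
\end{lemma}

\begin{proof}
We may assume that $g$ is the indicator of a subset $A$ of one set
$E=E(W,m,M)$ with $W\subseteq\R_-$. The restriction of $Q_k$ to $E$ is
finite, and invariant under the shuffles that fix $W$ pointwise. Under this
measure the sequence $h\circ\ph_r$ is exchangeable, once finitely many
terms are dropped. By de Finetti's theorem and the law of large numbers,
its averages converge almost everywhere.

Suppose that $A$ is determined by a bounded part of $\R_-$. Then $A$ is
invariant under $\ph_r$ for large $r$, so
$\int_Ah\,dQ_k=\int_Ah\circ\ph_r\,dQ_k$. Bounded convergence gives the
assertion for such $A$. These sets form an algebra generating the subsets
of $E$ determined by $\omega^-$, and both sides are finite measures in $A$.
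\end{proof}

\begin{cor}\label{COR:NEW}
Almost surely the following holds for every full tuple $s$. If pin $i$ of
$L(s)$ is new, then every edge of $G$ that contains $s_i$ contains all
entries of $s$.
\end{cor}

\begin{proof}
Let $h$ indicate that $\omega[[-N,N)]$ has an edge containing pin $i$ but
not all pins. If $i$ is new in $\omega^-$, then $\bar h(\omega^-)=0$. Apply
Lemma \ref{LEM:PREDICT} for every $N$, and then \eqref{EQ:PALM}.
\end{proof}

\subsection{Adding one level}

We define two families of kernels. First, the image of $q_k|_{\OO_k}$ under
$\partial$ is $\sigma$-finite. Indeed, $\partial\beta\in E(W,m,M)$ implies
$\beta\in E(W,m,M)$, and the sets $\{\beta:~\partial\beta\in E(W,m,M)\}$
with $W\subseteq\R_-$ cover $\OO_k$. So Lemma \ref{LEM:KERNEL} gives
probability measures $\kappa_k(\alpha)$ that disintegrate $q_k|_{\OO_k}$
over $\alpha=\partial\beta$. On the exceptional null set we take
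$\kappa_k(\alpha)=\delta_\alpha$.

Second, let $j<k$, and let $A$ be a set of full $j$-links with $q_j(A)=0$.
By \eqref{EQ:PALM}, almost surely no tuple $p$ in $\R_+$ has $L(p)\in A$.
Since $L(p,t)|_j=L(p)$, it follows that $q_k\{\beta:~\beta|_j\in A\}=0$.
Lemma \ref{LEM:KERNEL} now gives measures $\kappa_{j,k}(\alpha)$, possibly
infinite, concentrated on $\{\beta\in\NN_{j,k}:~\beta|_j=\alpha\}$, with
\begin{equation}\label{EQ:DIS}
q_k|_{\NN_{j,k}}=\int\kappa_{j,k}(\alpha)\,q_j(d\alpha).
\end{equation}
The measures $q_k$ are symmetric in the pins. By averaging, we may
therefore assume that $\kappa_k$ is equivariant under all permutations of
the pins, and $\kappa_{j,k}$ under those that preserve $\{1,\dots,j\}$.

Let $G_k$ consist of the edges of $G$ with at most $k$ entries in $\R_+$.
The structure $G_{k-1}$ determines the links of all tuples of length less
than $k$. It also determines the old $k$-tuples $s$ and their boundaries
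$\partial L(s)$.

Every full $k$-set that is not old can be listed in exactly one way as
$(p,t)$, where $p$ and $t$ are increasing tuples and
$L(p,t)\in\NN_{j,k}$, $j$ being the length of $p$. Let $\Pi_k$ be the point
process of the resulting triples $(p,t,L(p,t))$. Let $H_k$ denote $G_{k-1}$
together with the links of the old $k$-tuples. The nonnegative entries of
any edge form a full set, so $H_k$ and $\Pi_k$ determine $G_k$.

\begin{prop}\label{PROP:LEVEL}
Let $k\ge1$.

\smallskip
{\rm(i)} Given $G_{k-1}$, the links $L(s)$ of the increasing old $k$-tuples
are independent, with laws $\kappa_k(\partial L(s))$.

\smallskip
{\rm(ii)} Given $H_k$, the process $\Pi_k$ is Poisson with intensity
\[
\Lambda=\sum_{j<k}\ \sum_p\delta_p\otimes dt\otimes\kappa_{j,k}(L(p)).
\]
Here $p$ ranges over the increasing full $j$-tuples, and $dt$ is Lebesgue
measure on the increasing $(k-j)$-tuples in $\R_+$.
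\end{prop}

\begin{proof}
(i) Let $g\ge0$ be Borel and let $h$ be local. Shuffles commute with
$\partial$, so $\overline{h\circ\partial}=\bar h\circ\partial$. We use
Lemma \ref{LEM:PREDICT}, the definition of $\kappa_k$, and Lemma
\ref{LEM:PREDICT} again. With all integrals restricted to links in $\OO_k$,
this gives
\begin{align*}
\int g(\omega^-)h(\partial\omega)\,dQ_k
&=\int g(\beta)\bar h(\partial\beta)\,dq_k
=\int\kappa_kg(\partial\beta)\,\bar h(\partial\beta)\,dq_k\\
&=\int\kappa_kg(\partial\omega^-)\,h(\partial\omega)\,dQ_k.
\end{align*}
The equality of the outer terms extends to all Borel $h\ge0$. To see this,
take $g$ bounded and supported on a set $\{\partial\beta\in E(W,m,M)\}$,
use the monotone class theorem, and sum. By Fubini's theorem and
\eqref{EQ:PALM}, for all Borel $F\ge0$,
\begin{equation}\label{EQ:OLD}
\E\sum_{s\text{ old}}g(L(s))F(s,\partial G^s)
=\E\sum_{s\text{ old}}\kappa_kg(\partial L(s))F(s,\partial G^s).
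\end{equation}

The pair $(s,\partial G^s)$ determines every edge that does not contain all
of $s$. So it determines $G_{k-1}$ and the links of all other $k$-sets.
Enumerate the increasing old tuples as $s^1,s^2,\dots$, measurably in terms
of $G_{k-1}$. In \eqref{EQ:OLD}, let $F$ be the indicator of $s=s^r$ times
an arbitrary nonnegative function of $G_{k-1},L(s^1),\dots,L(s^{r-1})$. We
find that the conditional law of $L(s^r)$, given these variables, is
$\kappa_k(\partial L(s^r))$. This proves (i).

(ii) Let $g\ge0$ be supported on $\NN_{j,k}$, and let $h$ be a local
function of $j$-pinned structures. We apply Lemma \ref{LEM:PREDICT} with
$k$ pins, then \eqref{EQ:DIS}, and then Lemma \ref{LEM:PREDICT} with $j$
pins:
\begin{align*}
\int g(\omega^-)h(\omega|_j)\,dQ_k
&=\int g(\beta)\bar h(\beta|_j)\,dq_k
=\int(\kappa_{j,k}g)\,\bar h\,dq_j\\
&=\int_{\omega^-\text{ full}}\kappa_{j,k}g(\omega^-)\,h(\omega)\,dQ_j.
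\end{align*}
These integrals are finite when $g$ is $q_k$-integrable. Hence the identity
extends from products $gh$ to all nonnegative Borel functions of the two
arguments.

Let $G-t$ be $G$ without the edges that meet $t$. Then
$G^{(p,t)}|_j=(G-t)^p$. Applying \eqref{EQ:PALM} on both sides and summing
over $j$, we get
\begin{equation}\label{EQ:NEW}
\E\sum_{z=(p,t,\beta)\in\Pi_k}F(z,G-t)=\E\int F(z,G)\,\Lambda(dz).
\end{equation}

By Corollary \ref{COR:NEW}, every edge that meets $t$ contains all $k$
entries of $(p,t)$. So deleting $t$ changes neither $G_{k-1}$ nor the link
of any other $k$-set. Thus it leaves $H_k$ unchanged, and removes exactly
the point $z$ from $\Pi_k$. This makes \eqref{EQ:NEW} Mecke's equation for
$\Pi_k$, conditionally on $H_k$.

We recall why this forces the Poisson law. Let $w(z)\ge0$ be a function
that may depend on $H_k$, with $\int w\,d\Lambda\le1$. Put
$Y=\sum_{z\in\Pi_k}w(z)$ and $\psi(\theta)=\E(e^{-\theta Y}\mid H_k)$,
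using a regular conditional law. Equation \eqref{EQ:NEW} gives
$\E(Y\mid H_k)\le1$ and
\[
-\psi'(\theta)=\E(Ye^{-\theta Y}\mid H_k)
=\psi(\theta)\int we^{-\theta w}\,d\Lambda.
\]
Almost surely this holds for all rational $\theta\ge0$, and by continuity
for all $\theta\ge0$. So
$\psi(1)=\exp\bigl(-\int(1-e^{-w})\,d\Lambda\bigr)$.

An enumeration of the tuples $p$ and the weight functions of Lemma
\ref{LEM:KERNEL} give an exhaustion by sets of finite $\Lambda$-measure
that is measurable in $H_k$. The same computation applies on each event
$\{\int w\,d\Lambda\le M\}$, so by monotone convergence the formula holds
for all $w\ge0$. It is the Laplace functional of the asserted Poisson
process.
\end{proof}

\subsection{The representing rule}

\begin{thm}\label{THM:STRUCT}
Every exchangeable structure on $\R_+$ has the law of the structure
generated from the Poisson hierarchy by some rule.
\end{thm}

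\begin{proof}
A probability kernel into a standard Borel space is the image of Lebesgue
measure on $[0,1]$ under a jointly Borel map \cite[Lemma 3.22]{Kal02}.
Choose such maps $g_0(\cdot)$ for the law of $G_0$, and
$g_k(\alpha,\cdot)$ for $\kappa_k(\alpha)$.

The level sets $\{1/(n+1)<\rho\le1/n\}$ of a weight function split
$\kappa_{j,k}$ into countably many finite kernels. Laying these side by
side on $\R_+$, we get a Borel map
$g_{j,k}(\alpha,\cdot):~\R_+\to\NN_{j,k}\cup\{\dagger\}$ under which the
image of Lebesgue measure, restricted to $\NN_{j,k}$, is
$\kappa_{j,k}(\alpha)$. The symbol $\dagger$ is taken on the unused part of
$\R_+$.

We build structures $G'_0\subseteq G'_1\subseteq\dots$ on $\R$ from
$\Omega$, and declare some nodes of $\Omega$ \emph{alive}. Links now refer
to these structures. Put $G'_0=g_0(\zeta_\emptyset)$. At level $k$ do the
following.
\begin{itemize}
\item For each closed $k$-set $S$ of alive nodes that is not a birth set,
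list $S$ as $s$ by increasing $u$-values. Give $s$ the link
$g_k(\partial L(s),\zeta_S)$.
\item For each cluster born at level $k$ whose parent set consists of alive
nodes, list the parent set as $p$ and the cluster as $t$, each by
increasing $u$-values. Let $j$ be the length of $p$, and $x$ the feature of
the cluster. If $g_{j,k}(L(p),x)\ne\dagger$, declare the cluster alive and
give $(p,t)$ this link.
\end{itemize}
In both cases we add only edges whose set of nonnegative entries is the
$k$-set in question.

The nonnegative entries of every edge form a closed set of alive nodes.
Conversely, the birth set of an alive node is the set of nonnegative
entries of some edge, because its link is full and has a new pin. Closed
sets are the unions of birth sets. It follows that the full sets are
exactly the closed sets of alive nodes, and that the old sets are those
nonempty ones among them which are not birth sets.

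Condition on the hierarchy below level $k$. The variables $\zeta_S$ and the
Poisson processes used at level $k$ are independent of this and of each
other. The kernels are equivariant, so listing sets by $u$-values instead
of positions does not change the law of the added edges. Hence the
transition from $G'_{k-1}$ to $G'_k$ is the one described in Proposition
\ref{PROP:LEVEL}. By induction $G'_k$ has the law of $G_k$, and so
$G'=\bigcup_kG'_k$ has the law of $G$.

Finally, induction on the length shows that for a closed tuple $s$, both
the event that its entries are alive and its link are Borel functions of
$\tau(s)$. Let $A_i$ be the set of types in $\TT_{k_i}$ for which the
entries are alive and the $i$-th relation of the link contains the tuple of
pins $(1,\dots,k_i)$. This rule generates $G'[\R_+]$.
\end{proof}

\section{Random measures and hypergraph limits}

\subsection{Measures as decorated hypergraphs}

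Call a locally finite measure \emph{flat} if it has the form
\begin{equation}\label{EQ:FLAT}
\sum_\pi\sum_sw_\pi(s)\lambda_\pi^s,
\end{equation}
where the coefficients are nonnegative and countably many of them are
nonzero. The $\lambda_\pi^s$ are multiples of Lebesgue measure on distinct
affine subspaces. So they are mutually singular, and the coefficients are
unique. The same holds on a cube $W^d$, for tuples $s$ in the window $W$.

We encode the coefficients by the relations
\[
R_{\pi,r}=\{s:~w_\pi(s)>r\}\qquad(r>0\text{ rational}).
\]
These form a structure, because the measure is locally finite. The
structures obtained in this way form a Borel set, and \eqref{EQ:FLAT} is a
Borel injection on it. By the Lusin--Souslin theorem, the flat measures
form a Borel set and the encoding is Borel. It also commutes with shuffles.

\begin{lemma}\label{LEM:FLAT}
An exchangeable random measure $\xi$ on $\R_+^d$ is almost surely flat.
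\end{lemma}

\begin{proof}
By uniqueness of the coefficients, it suffices to work on $W^d$ with
$W=[0,N)$. Fix a finite measure $\mu$ on $W^d$. Let $Z$ be the countable
set of atoms of its one-dimensional marginals, and let $U_z$ $(z\in Z)$ be
independent uniform points of $W$.

For $x\in W^d$, replace each coordinate value $z\in Z$ by $U_z$, and the
distinct remaining values by further independent uniform points. Let
$K_U(x)$ be the law of the result, given the $U_z$. Then
$\mu^*=\int K_U(x)\,\mu(dx)$ is almost surely flat.

Let $\ph_n$ be as in Lemma \ref{LEM:RELABEL}, and let $h_1,\dots,h_r$ be
continuous on the closed cube. Then
\[
\E\prod_{i=1}^r\int h_i\,d(\ph_n\mu)
=\int\E\prod_{i=1}^rh_i(\ph_nx^i)\,\mu(dx^1)\cdots\mu(dx^r).
\]
As $n\to\infty$, the distinct coordinate values of $x^1,\dots,x^r$ are sent
to asymptotically independent uniform points. For almost every
$(x^1,\dots,x^r)$, a value shared by two different $x^i$ belongs to $Z$. So
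the right side tends to $\E\prod_i\int h_i\,d\mu^*$.

The measures of a given total mass on the closed cube form a compact space.
By the Stone--Weierstrass theorem, $\ph_n\mu\to\mu^*$ in law. Apply this
conditionally on $\mu=\xi|_{W^d}$. Since $\ph_n\mu$ has the law of $\mu$,
so does the flat measure $\mu^*$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{THM:MAIN}
Let $d\ge1$. A random measure $\xi$ on $\R_+^d$ is jointly exchangeable if
and only if it has the law of $\xi_f$ for some admissible hypergraphex $f$.
In this case $f$ can be chosen unmixed if and only if, for every positive
integer $N$, the restrictions of $\xi$ to $[0,N)^d$ and $[N,2N)^d$ are
independent.
\end{thm}

By the transfer theorem \cite[Theorem 6.10]{Kal02}, one can then construct
$\Omega$ on an extension of the probability space so that $\xi=\xi_f$
almost surely.

\begin{proof}
We have seen that $\xi_f$ is exchangeable. Conversely, by Lemma
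\ref{LEM:FLAT}, an exchangeable $\xi$ is encoded by an exchangeable
structure $(R_{\pi,r})$. Let $(A_{\pi,r})$ be a rule for it, given by
Theorem \ref{THM:STRUCT}. Put $f_\pi(\tau)=\sup\{r:~\tau\in A_{\pi,r}\}$,
with the value $0$ if this set is empty or unbounded. Then $\xi_f$ has the
law of $\xi$.

Given $\zeta_\emptyset$, the two restrictions of $\xi_f$ are independent
and, up to translation, identically distributed. So they are independent if
$f$ is unmixed. Conversely, suppose that they are independent, and let $h$
be a bounded function of the first one. Then
\[
\E\bigl(\E(h\mid\zeta_\emptyset)^2\bigr)=(\E h)^2,
\]
so $\E(h\mid\zeta_\emptyset)$ is constant. Countably many such $h$
determine the law. Hence we may fix $\zeta_\emptyset$ at almost any value
without changing the law of $\xi_f$.
\end{proof}

\subsection{Local finiteness}

For a closed set $S$, let $F(S)$ be the sum of $f_\pi(\tau(s))$ over all
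orderings $s$ of $S$ and all $\pi$ with $k(\pi)=|S|$. Then
\begin{equation}\label{EQ:MASS}
\xi_f([0,1)^d)=\sum_{\substack{S\subseteq[0,1)\text{ closed}\\|S|\le d}}F(S).
\end{equation}
We shall use the following \emph{covering argument}. Cut $[0,N)$ into
intervals of length $1/d$. Any set of at most $d$ points lies in a union of
$d$ of these intervals. There are finitely many such unions, and each has
measure $1$. It follows that $f$ is admissible if and only if
\eqref{EQ:MASS} is almost surely finite. This is unaffected if $F$ is
replaced by $\min(F,1)$.

The criterion is recursive, like the one of Kallenberg and Szulga \cite{KS}
for multiple Poisson integrals. Fix a type $\tau$, and let $P$ be the set
of extra nodes of $\Omega_\tau$. Let $g$ be a $[0,1]$-valued Borel function
of the types of closed sets $S\supsetneq P$. Assume that it does not depend
on the order of $S\setminus P$, and that it vanishes when $|S|>d$. We call
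$g$ \emph{summable over $P$} if the sum of $g(S)$ over these sets with
$S\setminus P\subseteq[0,1)$ is almost surely finite. By \eqref{EQ:MECKE},
the expectation of this sum is
\[
Dg(P)=\sum_{r\ge1}\frac1{r!}\int g\,dm_r(\cdot\mid\tau).
\]
The same notions apply over any closed $T\supsetneq P$, given its type.

We define \emph{heavy} sets by downward induction on their size. For a
closed $T\supseteq P$, let $g_T(S)=g(S)$ if there is no heavy $U$ with
$T\subsetneq U\subseteq S$, and $g_T(S)=0$ otherwise. A closed set
$T\supsetneq P$ is heavy if $Dg_T(T)>1$. Sets of size at least $d$ are
never heavy.

\begin{prop}\label{PROP:FIN}
The function $g$ is summable over $P$ if and only if

\smallskip
{\rm(i)} $Dg_P(P)<\infty$;

\smallskip
{\rm(ii)} the indicator of the heavy sets is summable over $P$;

\smallskip
{\rm(iii)} $g$ is summable over $T$ for almost every type of a heavy set
$T$.
\end{prop}

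In (ii) the bound $d$ drops by one, and in (iii) the base grows. So the
recursion ends, and expresses summability through Lebesgue integrals.
Applying it to $\min(F,1)$ over the empty set, for almost every
$\zeta_\emptyset$, decides admissibility. For $d=2$ we recover the
conditions in \cite[Chapter 9]{Kal05}, as corrected in \cite{BCDS2}.

\begin{proof}
Assume (i)--(iii). By (i), the sets containing no heavy set contribute a
finite sum. By (ii), there are finitely many heavy sets. By (iii) and
\eqref{EQ:MECKE}, the supersets of each contribute a finite sum.

For the converse we need a second moment bound. Let $T\supseteq P$, let
$0\le h\le g_T$, and suppose that $1<Dh(T)<\infty$. Let $X$ be the sum of
$h$ in the hierarchy over $T$, so that $\E X=Dh(T)$. For every closed
$U\supsetneq T$ we have $Dh(U)\le1$: if $U$ is heavy then $h$ vanishes on
its supersets, and otherwise $h\le g_U$ on them.

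Sort the pairs $(S,S')$ in $X^2$ by the closed set $U=S\cap S'$, and apply
\eqref{EQ:MECKE}. The types of $S$ and $S'$ share exactly the coordinates
of the type of $U$. So the pairs with $U=T$ contribute $(\E X)^2$. For a
given $S$ there are at most $2^d$ other choices of $U$, and each
contributes at most $h(S)(h(U)+Dh(U))\le2h(S)$. Thus
$\E X^2\le(\E X)^2+2^{d+1}\E X$. The Paley--Zygmund inequality gives
\begin{equation}\label{EQ:PZ}
\Pr(X>\E X/2)\ge c:=\frac1{4(1+2^{d+1})}.
\end{equation}
We apply this to the functions $h$ obtained from $g_T$ by bounding the
features of the nodes outside $T$. They have $Dh(T)<\infty$, and they
increase to $g_T$.

Now let $g$ be summable over $P$. Condition (iii) follows from
\eqref{EQ:MECKE}. If (i) failed, then \eqref{EQ:PZ} would make the sum
infinite with probability at least $c$.

Suppose that (ii) fails. Condition on the closed sets in $P\cup[0,1)$ and
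their types, and assume that infinitely many of them are heavy. For each
heavy $T$, the closed sets in $T\cup[1,2)$ are distributed as in the
hierarchy over $T$. By \eqref{EQ:PZ}, with probability at least $c$ the
proper supersets of $T$ among them contribute more than $1/2$. So with
probability at least $c$ this happens for infinitely many $T$. Different
$T$ give different supersets, and hence the sum over $[0,2)$ is infinite
with positive probability. This contradicts the covering argument.
\end{proof}

\subsection{Uniqueness}

The next theorem corresponds to Hoover's equivalence criterion for arrays
\cite{Hoo}. For simple graphs, a more explicit criterion is due to Borgs,
Chayes, Cohn and L.M.~Lov\'asz \cite{BCCL}.

Let $\Omega_{\le d}$ be the system of pairs $(s,\tau(s))$, where $s$ is
closed and has length at most $d$. Consider Borel maps
$\gamma_k:~\TT_k\to\TT_k\cup\{\dagger\}$ for $0\le k\le d$. Apply them to
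all types in $\Omega_{\le d}$, and discard the tuples sent to $\dagger$. We
call $\gamma=(\gamma_k)$ \emph{measure preserving} if the result again has
the law of $\Omega_{\le d}$. In that case the image of $m_k$ under
$\gamma_k$, restricted to $\TT_k$, is $m_k$. We put $f_\pi(\dagger)=0$.

\begin{thm}\label{THM:UNIQ}
Two admissible hypergraphexes $f$ and $f'$ generate the same law if and
only if there are measure preserving $\gamma$ and $\gamma'$ such that
$f\circ\gamma=f'\circ\gamma'$ almost everywhere.
\end{thm}

\begin{proof}
The condition is sufficient, since $f$ and $f\circ\gamma$ generate the same
law.

Conversely, couple two copies $\Omega_{\le d}$ and $\Omega'_{\le d}$ so
that they generate the same measure $\xi$ through $f$ and $f'$, and are
conditionally independent given $\xi$. This coupling is determined by the
laws of $(\Omega_{\le d},\xi)$ and $(\Omega'_{\le d},\xi)$, and so it is
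invariant under shuffles.

For each $k\le d$, choose countably many Borel sets $A\subseteq\TT_k$ that
cover $\TT_k$, separate its points, and have finite $m_k$-measure. The
relations $\{s:~\tau(s)\in A\}$ are almost surely locally finite, and they
encode $\Omega_{\le d}$. Together with the corresponding relations of
$\Omega'_{\le d}$, they form one exchangeable structure.

By Theorem \ref{THM:STRUCT}, this structure is generated by a rule from a
third hierarchy. So the type of a tuple in the third hierarchy determines,
in a Borel way, whether the tuple is closed in each of the first two, and
its type there. This defines measure preserving $\gamma$ and $\gamma'$ with
$\xi_{f\circ\gamma}=\xi_{f'\circ\gamma'}$ almost surely. The coefficients
in \eqref{EQ:FLAT} are unique, so \eqref{EQ:MECKE} gives
$f\circ\gamma=f'\circ\gamma'$ almost everywhere.
\end{proof}

\subsection{Convergence of sparse hypergraphs}

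A \emph{weighted hypergraph} is a function $a:~V^d\to[0,\infty)$, where $V$
is finite. For $p>0$, give the vertices independent uniform labels
$\theta_v\in[0,1/p)$, and put
\[
\xi(a,p)=\sum_{v\in V^d}a(v)\,\delta_{(\theta_{v_1},\dots,\theta_{v_d})}.
\]
Following \cite{BCCV}, we call a sequence $(a_n,p_n)$ with $p_n\to0$
\emph{sampling convergent} if $\xi(a_n,p_n)$ converges in law in the vague
topology.

For the adjacency arrays of $d$-uniform multihypergraphs whose number of
edges tends to infinity, the natural choice is
$p_n=(\sum_va_n(v))^{-1/d}$. The expected mass of $[0,N)^d$ is then at most
$N^d$, so every such sequence has a sampling convergent subsequence. No
bound on the multiplicities is needed.

\begin{thm}\label{THM:LIM}
The limit laws of sampling convergent sequences of weighted hypergraphs are
exactly the laws of $\xi_f$, where $f$ is an admissible unmixed
hypergraphex.
\end{thm}

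\begin{proof}
Let $\xi_n=\xi(a_n,p_n)$ converge in law to $\xi$. The masses
$\xi_n([0,N)^d)$ are tight. Given the set of vertices with labels in
$[0,N)$, these labels are independent and uniform. So the expected fraction
of the mass in $[0,N)^d$ that lies within distance $\delta$ of a fixed
hyperplane $x_i=z$ is at most $2\delta/N$. Hence $\xi$ almost surely
vanishes on each such hyperplane. Shuffles and restrictions to cubes are
therefore almost surely continuous at $\xi$. Any fixed shuffle preserves
the law of $\xi_n$ for large $n$, so $\xi$ is exchangeable.

Let $V_1$ and $V_2$ be the sets of vertices with labels in $[0,N)$ and in
$[N,2N)$. Enlarge $V_2$ to $V_2'$ by adding each vertex of $V_1$ with
probability $Np_n/(1-Np_n)$, with a second uniform label in $[N,2N)$. The
labelled samples $V_1$ and $V_2'$ are independent. Moreover, $V_2$ is
obtained from $V_2'$ by deleting vertices independently with probability
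$Np_n$, which removes an expected fraction at most $dNp_n$ of the mass. By
tightness, the removed mass tends to $0$ in probability. So the
restrictions of $\xi$ to $[0,N)^d$ and $[N,2N)^d$ are independent, and
Theorem \ref{THM:MAIN} applies.

Conversely, let $\xi=\xi_f$ with $f$ admissible and unmixed. Let $V_n$
consist of the $8^n$ dyadic intervals of length $2^{-n}$ in $[0,4^n)$. Put
\[
a_n(I_1,\dots,I_d)=\xi(I_1\times\dots\times I_d),\qquad p_n=4^{-n}.
\]
By exchangeability, listing the intervals in the order of their labels does
not change the law of the array $a_n$. The $i$-th smallest label is
$i2^{-n}+o(1)$ in probability, uniformly for bounded $i2^{-n}$. So
$\xi_n=\xi(a_n,p_n)$, with $a_n$ random, converges in law to $\xi$.

Take two independent labellings. The probability that some interval
receives a label in $[0,N)$ in both is at most $8^nN^216^{-n}\to0$. Since
$f$ is unmixed, the subarrays on disjoint sets of intervals are
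independent. Hence the variance of $\E(h(\xi_n)\mid\xi)$ tends to $0$, for
every bounded continuous $h$ that depends only on a bounded region. So
these conditional expectations tend to $\E h(\xi)$ in probability.

Countably many such $h$ determine convergence in law. Along a subsequence
the convergence holds almost surely for all of them, and almost every
realization of $(a_n)$ then gives a deterministic sequence with limit
$\xi$.
\end{proof}

\begin{cor}
Let $P_n$ be polynomials of degree at most $d$ with nonnegative
coefficients and no constant term, evaluated at independent
Bernoulli$(p_n)$ variables, where $p_n\to0$. The possible limit laws of
such sequences are exactly the laws of the almost surely finite sums
\eqref{EQ:MASS}, where $F\ge0$ is a Borel function of the type that depends
neither on the order of the nodes nor on $\zeta_\emptyset$.
\end{cor}

\begin{proof}
Since $X^2=X$ for a Bernoulli variable, the laws of these polynomials are
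those of the variables $\xi(a_n,p_n)([0,1)^d)$. If they converge, then the
measures $\xi(a_n,p_n)$ are tight by the covering argument, and Theorem
\ref{THM:LIM} applies to a subsequence. The limit measure vanishes on the
boundary of the cube, so the limit law is that of \eqref{EQ:MASS}.

Conversely, given $F$, choose for each $0\le k\le d$ one pattern $\pi$ with
$k(\pi)=k$, and put $f_\pi=F/k!$. Let the other $f_\pi$ vanish. Then $f$ is
admissible and unmixed, and Theorem \ref{THM:LIM} provides the polynomials.
\end{proof}

\section{Concluding remarks}

\begin{rem}
Theorem \ref{THM:STRUCT} allows countably many relations of unbounded
arity. So the proof of Theorem \ref{THM:MAIN} represents any countable
jointly exchangeable family of random measures, of arbitrary dimensions, by
a single hierarchy. By the Jordan decomposition, this includes signed
measures of locally finite variation. Separately exchangeable measures are
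jointly exchangeable, so they also have the form \eqref{EQ:XI}.
\end{rem}

\begin{rem}
Local finiteness is essential to our argument, since it gives the sets of
finite measure in Lemma \ref{LEM:PALM}. We have not treated processes with
exchangeable increments and unbounded variation. A representation for these
would have to combine the Poisson hierarchy with the Gaussian expansions of
\cite[Chapter 8]{Kal05}.
\end{rem}

\begin{rem}
For graphs, sampling convergence is described analytically by the weak
kernel metric of \cite{BCCL}. We do not construct such a metric for
hypergraphexes. It would be interesting to have one, together with a
counting lemma for all shapes.
\end{rem}

\end{document}
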